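# Online Matching with Polylogarithmic Replacements in General Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vertices of a graph are requested one at a time, and each request reveals the edges at its vertex. A matching that covers as many requested vertices as possible must be kept throughout. This framework includes online bipartite matching with replacements, matching with deadlines, and degree-constrained subgraphs. In the bipartite problem, shortest augmenting paths are known to change $O(\log^2 n)$ edges per request on average. That analysis rests on fractional server loads, which do not detect the obstructions created by odd cycles. We prove that the shortest path rule changes $O(\log^4 n)$ edges per request on average in every graph, for every order of $n$ requests. Since $\Omega(\log n)$ changes can be necessary, the amortized cost in general graphs is polylogarithmic. The proof replaces server loads by subspaces built from the rows of the Tutte matrix.

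## 1 Introduction

Many allocation problems call for a matching that stays optimal while demand accumulates. Examples include assigning clients to servers (Grove, Kao, Krishnan, and Vitter, 1995; Chaudhuri, Daskalakis, Kleinberg, and Lin, 2009), pairing participants as their deadlines pass (Huang et al., 2020), and building networks with prescribed degrees. Earlier decisions can be revised, but each revision has a cost. The question is how many revisions exact optimality requires.

The literature has concentrated on bipartite graphs in which one side arrives online. With $n$ arrivals, Grove et al. (1995) show that $\Omega(n\log n)$ replacements can be necessary. Bosek, Leniowski, Sankowski, and Zych (2014) achieve $O(n^{3/2})$. Bernstein, Holm, and Rotenberg (2019) prove that augmenting along shortest paths costs $O(n\log^2 n)$, and Buchbinder, Gupta, Hathcock, Karlin, and Sarkar (2024) extend this bound to the intersection of a partition matroid with an arbitrary matroid.

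Markets such as ride sharing and kidney exchange do not have two sides, and the bipartite analysis does not extend to them. It shows that a long augmenting path can occur only when some set of servers is nearly full in every fractional assignment. In a general graph, paths can be long even though a fractional solution leaves every server idle. To our knowledge, no bound below the trivial $O(n^2)$ was available once odd cycles are allowed.

This paper shows that the shortest path rule makes $O(n\log^4 n)$ replacements in an arbitrary graph. The rule is deterministic, runs in polynomial time, and needs no knowledge of $n$. Ties may be broken arbitrarily, and the input may be chosen adaptively. Table 1 places the result in the literature.

| Graph class | Irrevocable, approximate | Optimal, with replacements |
|---|---|---|
| Bipartite | Karp, Vazirani, and Vazirani (1990) | Bosek et al. (2014); Bernstein et al. (2019) |
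| General | Huang et al. (2020) | This paper |

*Table 1: Online matching models in which all edges of a vertex are known when it must be served.*

The main new ingredient is the measure of progress. We maintain a subspace that contains the Tutte matrix rows of the accepted vertices. Each expensive request lowers the excess dimension of this subspace by one. Before such a request we may have to enlarge the subspace, and we show that every added dimension makes many coordinates vanish or become proportional modulo the subspace. Vanishing coordinates correspond to the nearly full servers of the bipartite theory. Proportional coordinates account for blossoms. Each coordinate is charged only logarithmically often.

Several classical tools enter the proof. We organize alternating paths by a blossom search in the tradition of Edmonds (1965) and Micali and Vazirani (1980), in the primal-dual form explained by Gabow (2017). The non-principal minors of the Tutte matrix that we use are a simple case of the path-matchings of Cunningham and Geelen (1997). The search radius is selected by ball growing, as in Leighton and Rao (1999). The plan of counting the paths above each length threshold follows Hopcroft and Karp (1973) and Bernstein et al. (2019).

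Other related work addresses different questions. Angelopoulos, Dürr, and Jin (2020), Baligacs et al. (2026), and Llancamán and Soto (2026) restrict the budget for revisions and study the resulting approximation. Csóka and Lippner (2017) obtain short augmenting paths in non-bipartite graphs under regularity and expansion assumptions. We require exact optimality and make no assumption on the graph.

Section 2 defines the problem and gives three examples. Section 3 explains the obstacles. Section 4 introduces the algebraic representation, and Section 5 states the replacement bounds. Section 6 concludes, and the appendix contains all proofs.

## 2 Setup and Examples

Let $G=(V,E)$ be a finite simple graph. Distinct vertices $v_1,\dots,v_n$ are *requested* in this order, where $n\ge2$. Some vertices may never be requested. The request of $v_t$ reveals all edges incident to $v_t$, including those whose other end has not been requested.

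After request $t$, the algorithm must hold a matching $M_t$ of revealed edges that covers as many of $v_1,\dots,v_t$ as any matching of $G$ does. With $M_0=\emptyset$, its number of *replacements* is
$$
\sum_{t=1}^n |M_t\,\triangle\, M_{t-1}|.
$$

Suppose that a matching $M$ covers a set $R$ and leaves $v$ uncovered. An *improving path* for $(M,R,v)$ is a simple $M$-alternating path that starts at $v$ and either

- ends at another uncovered vertex, or
- ends with an edge of $M$ at a vertex outside $R$.

Throughout, the *length* of an alternating path is the number of its edges outside $M$. Switching $M$ along an improving path of length $\ell$ changes at most $2\ell$ edges and gives a matching that covers $R\cup\{v\}$.

The *shortest path rule* keeps a matching $M$ and a set $R$ of accepted vertices, both initially empty. It handles a request $v$ as follows.

1. If $M$ covers $v$, add $v$ to $R$.
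2. Otherwise, if an improving path exists, switch $M$ along a shortest one and add $v$ to $R$.
3. Otherwise, do nothing.

A shortest improving path can be found by a weighted matching computation.

**Proposition 1.** *The shortest path rule uses only revealed edges. After every request, its matching covers the maximum possible number of requested vertices.*

### 2.1 Example I: Clients and Servers

Let $G$ be bipartite, with clients on one side and servers on the other, and request only the clients. The number of covered requests is then the size of the matching. This is the problem of Grove et al. (1995), and the rule above is the shortest augmenting path protocol analyzed by Bernstein et al. (2019). ▲

### 2.2 Example II: Matching with Deadlines

In the fully online model of Huang et al. (2020), the vertices of a general graph enter over time. Each has a deadline, by which all of its neighbors have entered. Request each vertex at its deadline. The algorithm must then serve as many expired vertices as possible at all times. After the last deadline, it holds a maximum matching of the entire graph. ▲

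### 2.3 Example III: Degree Constraints

Give each vertex $u$ a known integer capacity $c(u)$. We seek a subgraph that respects the capacities and maximizes the total degree of the requested vertices.

The standard reduction to matching works online. Replace $u$ by $c(u)$ copies. Replace each edge $e=uz$ by two adjacent vertices, one joined to the copies of $u$ and the other to the copies of $z$. When $u$ is requested, first request both vertices of each newly revealed edge, and then request the copies of $u$.

The two vertices of a new edge can be matched to each other, so both are accepted. Select $e$ exactly when they are not matched to each other. The degree of $u$ then equals the number of its covered copies. ▲

## 3 Issues

### 3.1 Quadratic Cost under Stronger Objectives

One might ask for a maximum matching of the revealed graph at all times. The path example of Bernstein et al. (2019) rules this out. Request the vertices of a long path from the middle outward, alternating between the two ends. After every second request the revealed path has a unique perfect matching, and consecutive ones are disjoint. Every algorithm therefore pays $\Omega(n^2)$.

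The same holds for a maximum matching of the graph induced by the requested vertices. The objective of Section 2 avoids this obstruction. It still produces a maximum matching at all times in Example I, and at the end in Example II.

### 3.2 Failure of Fractional Certificates

Take any instance of Example I. Attach to each client two new vertices that form a triangle with it, and request them just before the client. To cover all three, a matching must pair the two new vertices and send the client to a server. The original problem is therefore still present.

A fractional matching, however, can put weight $1/2$ on each triangle edge and use no server. Fractional loads carry no information about this instance.

Contracting odd sets does not resolve the difficulty. The relevant sets change from one request to the next, and most of a long path may lie inside them. The analysis must also account for the interiors of these sets.

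## 4 Algebraic Representation

Let $\mathbb F=\mathbb Q(x_e:e\in E)$, where the $x_e$ are indeterminates. Order $V$ arbitrarily. The *Tutte matrix* $T$ has $T_{uz}=x_{uz}=-T_{zu}$ for each edge $uz$ with $u<z$, and is zero elsewhere. We write $T_u\in\mathbb F^V$ for its rows and $e_u$ for the unit vectors. For $X\subseteq V$, let $\mathbb F^X$ be the space of vectors supported on $X$. These objects are used only in the analysis.

Fix an integer $q\ge1$ and a set $S\subseteq V$ with $|S|\le2^q$. Let $W$ be a subspace of $\mathbb F^V$. A vertex $u\in S$ is *null* for $W$ if $e_u\in W$. The other vertices of $S$ are partitioned into *$W$-classes*: two of them are in the same class if their unit vectors are proportional modulo $W$.

For subspaces $W\subseteq W'$, call $u\in S$ *charged* if it is not null for $W$ and one of the following holds:

- $u$ is null for $W'$;
- the $W'$-class of $u$ is at least twice as large as its $W$-class.

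Let $D(W,W')$ be the set of charged vertices.

**Lemma 4.1 (Charges).**

(i) *If $W\subseteq W'\subseteq W''$, then $D(W,W')\subseteq D(W,W'')$.*

(ii) *If $W_1\subseteq W_1'\subseteq W_2\subseteq W_2'\subseteq\cdots$, then each vertex lies in at most $q+1$ of the sets $D(W_i,W_i')$.*

(iii) *Let $u,z\in S\setminus D(W,W')$ be distinct, and let $\alpha,\gamma\in\mathbb F$ be nonzero. If $\alpha e_u+\gamma e_z\in W'$, then $\alpha e_u+\gamma e_z\in W$.*

The next theorem converts the absence of a short improving path into many charges per added dimension. All logarithms are to base two.

**Theorem 4.1 (Representation).** *Let $M$ be a matching that covers $R$ and leaves $v$ uncovered. Suppose that $S$ contains $v$ and all vertices covered by $M$. Let $\Delta\ge1$ be an integer, and suppose that $(M,R,v)$ has no improving path of length at most $2\Delta(q+1)+1$.*

*Then every subspace $W$ containing $\{T_u:u\in R\}$ has an extension $W'\supseteq W$ such that $T_v\in W'$ and*
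$$
\dim W'-\dim W\le\frac{4+6\log\Delta}{\Delta}\,|D(W,W')|.
$$

To see the idea, first consider Example I and explore the alternating paths from $v$ up to some radius. Modulo the rows of the explored clients, the unit vector of each explored server is a combination of those on the frontier. Adding the frontier to $W$ thus makes all explored servers null. If the exploration can continue for long, then at some radius the non-null part of the frontier is small relative to the number of charges.

In a general graph, each blossom leaves one more coordinate undetermined, and there may be too many blossoms to add all of these coordinates. The Tutte matrix of a blossom has a one-dimensional kernel. For small blossoms, we add only vectors orthogonal to this kernel. The vertices of such a blossom then become proportional modulo $W'$. By Lemma 4.1(iii), the relations among its uncharged vertices were already in $W$, so they cost nothing. This works whenever the blossom has no edge to another even vertex of the exploration. A counting argument shows that the exceptions are rare on average over the radius.

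## 5 Bounds on the Number of Replacements

Let $\ell_t$ be the length of the path used at request $t$, with $\ell_t=0$ if no path is used. Set $q=\lceil\log(2n)\rceil$.

**Theorem 5.1 (Long Paths).** *For every integer $\Delta\ge1$,*
$$
\#\{t:\ell_t>2\Delta(q+1)+1\}\le\frac{2n(q+1)(4+6\log\Delta)}{\Delta}.
$$

Summing over the thresholds gives the main result.

**Theorem 5.2 (Total Replacements).** *For every graph and every sequence of $n$ requests, the shortest path rule makes $O(n\log^4n)$ replacements. The implied constant is absolute and does not depend on how ties are broken.*

In Example II, the bound applies with $n=|V|$. In Example III, it applies with $n$ equal to twice the number of revealed edges plus the total capacity of the requested vertices.

**Remark 1.** The proof concerns one completed run of the rule, with $G$ taken to be the graph revealed in that run. It therefore covers inputs chosen in response to the algorithm's decisions. ▲

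**Remark 2.** Two of the four logarithmic factors come from blossoms: one from the doubling of classes and one from the range of blossom sizes. If $G$ is bipartite, all blossoms in the proof are single vertices, and it suffices to charge only the vertices that become null. The argument then recovers the $O(n\log^2n)$ bound of Bernstein et al. (2019). ▲

## 6 Conclusion

An optimal matching of the requested vertices can be maintained in any graph at polylogarithmic amortized cost, and the shortest path rule achieves this. The proof measures progress by linear dependencies among the coordinates of the Tutte matrix, which record both saturated neighborhoods and the interiors of blossoms.

We do not determine the optimal power of the logarithm. The lower bound of Grove et al. (1995) and Theorem 5.2 place it between one and four.

# Appendix

## A Proofs

### A.1 Proof for Section 2: Correctness

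**Proof of Proposition 1.** Let $v=p_0,p_1,\dots$ be a shortest improving path in $G$. If an interior vertex $p_{2i}$ were outside $R$, the part ending at $p_{2i}$ would be a shorter improving path. Hence each edge $p_{2i}p_{2i+1}$ has an end in $R\cup\{v\}$ and has been revealed.

Suppose that $M$ leaves $v$ uncovered and that some matching $M^*$ covers $R\cup\{v\}$. The component of $v$ in $M\triangle M^*$ is a path. Its other end is uncovered by $M$ or by $M^*$, and in the second case it lies outside $R$. This path is improving.

Thus $v$ is accepted exactly when some matching covers $R\cup\{v\}$. The accepted vertices form a maximal coverable subset of the requested vertices. By Lemma B.2, this subset has maximum size. ∎

### A.2 Auxiliary Results Related to Section 4

Fix a matching $M$ and an uncovered vertex $v$. Let $H$ be the subgraph induced by $v$ and the covered vertices. Write $u'$ for the partner of $u$ in $M$. An *even path* is a simple alternating path that is either trivial, or begins with an edge outside $M$ and ends with an edge of $M$.

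We run a search in $H$. Each vertex is *unreached*, *inner*, or *outer*, and each outer vertex has an integer label $\lambda$. The outer vertices are partitioned into *current blossoms*, each with a distinguished *base*. The current blossoms and the inner vertices are the nodes of a rooted tree.

In round $0$, the vertex $v$ becomes outer with $\lambda(v)=0$, and $\{v\}$ is the root, with base $v$. In round $s=1,2,\dots$, apply the following steps in any order until neither is possible.

- **Grow.** Take an edge $uz$ with $u$ outer, $z$ unreached, and $2\lambda(u)+2\le s$. Make $z$ an inner child of the blossom of $u$. Make $z'$ outer with $\lambda(z')=\lambda(u)+1$. The set $\{z'\}$ becomes a current blossom with base $z'$, and it is the only child of $z$.
- **Shrink.** Take an edge $ab$ between different current blossoms with $\lambda(a)+\lambda(b)+1\le s$. Merge all nodes on the tree path between these blossoms into one current blossom. Its base is the base of their lowest common ancestor. Each inner vertex $x$ on this path becomes outer, with
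$$
\lambda(x)=\lambda(a)+\lambda(b)+1-\lambda(x').
$$

Only finitely many steps occur. Set $\lambda(u)=\infty$ if $u$ never becomes outer, and use the convention $\lambda(v')=\infty$.

A *blossom* is any set that is a current blossom at some moment. By construction, two blossoms are nested or disjoint. If $B$ has base $\beta$, then $M$ matches $B\setminus\{\beta\}$ perfectly. Every base is either $v$ or a vertex made outer by a grow step.

**Lemma A.1 (Labels).**

(i) *Every $u$ with a finite label is reached from $v$ by an even path of length $\lambda(u)$. If $u$ lies in a blossom $B$ with base $\beta$, then $B$ contains an even path from $\beta$ to $u$ of length $\lambda(u)-\lambda(\beta)$. In particular, for $u\in B\setminus\{\beta\}$,*
$$
\lambda(\beta)+1\le\lambda(u)\le\lambda(\beta)+(|B|-1)/2.
$$

(ii) *Partners $u,u'$ lie in a common blossom at the end of round $s$ if and only if $\lambda(u)+\lambda(u')\le s$.*

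(iii) *If $\lambda(w)<\lambda(w')$, then $\{w\}$ is a blossom. Every blossom $B$ with base $\beta$ satisfies $\lambda(\beta)\le\lambda(\beta')$ and is formed by the end of round $2\lambda(\beta)+|B|$.*

(iv) *Let $uz$ be an edge of $H$ with $\lambda(u)<\infty$. If $\lambda(z)<\infty$, then $u$ and $z$ lie in a common blossom at the end of round $\lambda(u)+\lambda(z)+1$. Otherwise, $\lambda(z')\le\lambda(u)+1$.*

**Proof of Lemma A.1.**

**Part (i).** We prove the statement about blossoms by induction over the steps. Suppose it holds for the current blossoms. Concatenate their internal paths with the edges used in grow steps. This gives an even path from the base $\beta$ of any current blossom to any outer vertex $u$ in or below it. The path has length $\lambda(u)-\lambda(\beta)$ and stays within the nodes of the corresponding tree path. Taking $\beta=v$ gives the first statement.

A grow step plainly preserves the hypothesis. Consider a shrink step on $ab$, and let $\beta$ be the new base. The concatenated paths serve all vertices that were already outer. Let $x$ be an absorbed inner vertex, say on the branch of $a$. Follow the path from $\beta$ to $b$, the edge $ba$, the reverse of the path from $x'$ to $a$, and the edge $x'x$. The two paths use disjoint sets of tree nodes, so the result is an even path. Its length is
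$$
\lambda(b)-\lambda(\beta)+1+\lambda(a)-\lambda(x')=\lambda(x)-\lambda(\beta).
$$

**Parts (ii)–(iv).** We first show by induction over the steps that the inequality required by each step holds with equality. Assume this for all steps so far. Then the following facts hold for the labels assigned so far.

(a) *A vertex made outer in round $s$ has $2\lambda\ge s$, with equality for a grow step.* For a shrink step, use $\lambda(x)=s-\lambda(x')$ and $2\lambda(x')\le s$.

(b) *If $z$ is unreached at the end of round $s-1$, then each labeled neighbor $u$ has $2\lambda(u)+2\ge s$.* If $u$ was outer at that time, this holds because no grow step was possible. Otherwise it follows from (a).

(c) *If $a,b$ are adjacent outer vertices and the later of them became outer in round $s$, then $\lambda(a)+\lambda(b)+1\ge s$.* Let $b$ be the later one. If it came from a grow step, then $\lambda(b)=s/2$, and (b) gives $\lambda(a)+1\ge s/2$. Otherwise $\lambda(b)=s-\lambda(b')$. In this case $b$ was first reached in round $2\lambda(b')$, so (b) gives $\lambda(a)+1\ge\lambda(b')$.

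Now consider the next step, in round $s$. For a grow step, equality follows from (b). For a shrink step, it follows from (c) if one end became outer in round $s$. If both ends were outer earlier, it holds because the step was impossible at the end of round $s-1$. This completes the induction.

An inner vertex $x$ is therefore absorbed in round $\lambda(x)+\lambda(x')$, if at all. This proves (ii). It also gives $\lambda(x)\ge\lambda(x')$, from which the first two assertions of (iii) follow. A singleton blossom is formed in round $2\lambda(\beta)$. Any other blossom is formed in round $\lambda(a)+\lambda(b)+1$ for some $a,b\in B$, and this is at most $2\lambda(\beta)+|B|$ by (i).

For (iv), suppose first that $\lambda(z)<\infty$. By (c), both vertices are outer at the end of round $\lambda(u)+\lambda(z)+1$. No shrink step is then possible, so they share a blossom. If $\lambda(z)=\infty$, then $z$ is inner when the search ends. It was first reached in round $2\lambda(z')$, and (b) applies. ∎

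We next slice the search by label. For an integer *level* $k\ge0$, define
$$
E_k=\{u:\lambda(u)\le k\},\qquad F_k=\{z:\lambda(z')=k+1\},\qquad C_k=E_k\cup\{z:\lambda(z')\le k+1\}.
$$
The sets $E_k$ and $C_k$ increase with $k$, and the sets $F_k$ are pairwise disjoint.

Call $w$ *locked* at level $k$ if $\lambda(w)\le k$ and $\lambda(w')>k+1$. The vertex $v$ is always locked. The set $C_k$ is the disjoint union of the partners of $E_k\setminus\{v\}$, the set $F_k$, and the locked vertices.

For a locked vertex $w$, let $B_k(w)$ be the current blossom containing $w$ at the end of round $k+\lambda(w)+1$. It exists by Lemma A.1(iii). Call $B_k(w)$ *isolated* at level $k$ if no edge joins it to $E_k\setminus B_k(w)$, and *active* at level $k$ otherwise. These two terms apply only to blossoms of the form $B_k(w)$.

**Lemma A.2 (Levels).**

(i) *The blossom $B_k(w)$ has base $w$, lies in $E_k$, and is disjoint from $F_k$. For fixed $k$, these blossoms are pairwise disjoint.*

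(ii) *Every neighbor in $H$ of a vertex of $E_k$ lies in $C_k$.*

(iii) *For every vertex $u$ and every integer $\Delta\ge1$,*
$$
\sum_{k\ge0}\ \sum_{\substack{B\text{ active at level }k\\ u\in B,\ |B|\le\Delta}}\frac1{|B|}\le3\log\Delta.
$$

**Proof of Lemma A.2.**

**Part (i).** Since $\lambda(w)+\lambda(w')>k+\lambda(w)+1$, Lemma A.1(ii) shows that $w$ has no partner in $B_k(w)$. Hence $w$ is the base. Any other vertex $u$ of this blossom satisfies
$$
\lambda(u)+\lambda(u')\le k+\lambda(w)+1\quad\text{and}\quad\lambda(u')\ge\lambda(w)+1.
$$
Thus $\lambda(u)\le k$, and by symmetry $\lambda(u')\le k$. The blossom therefore lies in $E_k$, avoids $F_k$, and has $w$ as its only locked vertex. Disjointness follows because blossoms are nested or disjoint.

**Part (ii).** Let $z$ be adjacent to $u\in E_k$, and suppose that $\lambda(z')>k+1$. By Lemma A.1(iv), $\lambda(z)$ is finite, and $u,z$ share a blossom at the end of round $\lambda(u)+\lambda(z)+1$. This number is less than $\lambda(z)+\lambda(z')$, so $z$ has no partner in that blossom and must be its base. Hence $\lambda(z)\le\lambda(u)\le k$.

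**Part (iii).** Suppose that $B=B_k(w)$ is active, with an edge from $a\in B$ to $z\in E_k\setminus B$. Let $\sigma(B)$ be the round in which $B$ is merged into a larger blossom. Lemma A.1(i) and (iv) give
$$
k+\lambda(w)+1<\sigma(B)\le\lambda(a)+k+1\le k+\lambda(w)+1+(|B|-1)/2.
$$
Both $w$ and $\sigma(B)$ are determined by $B$. A given blossom is therefore active at no more than $(|B|-1)/2$ levels. In particular, singletons are never active.

Fix a power of two $j$ with $2\le j\le\Delta$. The blossoms that contain $u$ and have size in $[j,2j)$ form a chain. If the chain is nonempty, let $B^*$ be its largest member, with base $\beta$. The blossom $B^*$ is active at fewer than $j$ levels.

Suppose that a smaller member equals $B_k(w)$. Then $B^*$ has not been formed at the end of round $k+\lambda(w)+1$. By Lemma A.1(iii),
$$
k+\lambda(w)+1<2\lambda(\beta)+2j.
$$
Since $\lambda(\beta)\le\lambda(w)\le k$, we obtain $\lambda(\beta)\le k<\lambda(\beta)+2j$.

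Thus there are at most $3j$ levels at which a member of the chain is active. By (i), each such level contributes at most $1/j$ to the sum. There are $\lfloor\log\Delta\rfloor$ values of $j$. ∎

For vectors in $\mathbb F^V$, write $\langle g,\kappa\rangle=\sum_ug_u\kappa_u$.

**Lemma A.3 (Elimination).**

(i) *Every blossom $B$ has a vector $\kappa^B$ with support exactly $B$ such that $\langle T_u,\kappa^B\rangle=0$ for all $u\in B$. If $B$ is isolated at level $k$, this equality holds for all $u\in E_k$.*

(ii) *Suppose that $T_u\in\mathbb F^{C_k}$ for all $u\in E_k$. Choose any $h_w\in B_k(w)$ for each locked vertex $w$, and put $Q=F_k\cup\{h_w:w\text{ locked}\}$. Then*
$$
\mathbb F^{C_k}=\operatorname{span}\{T_u:u\in E_k\setminus\{v\}\}+\mathbb F^Q.
$$

**Proof of Lemma A.3.**

**Part (i).** The matrix $T[B,B]$ is skew-symmetric of odd order, so it has a nonzero kernel vector. For each $u\in B$, switching along the even path from the base to $u$ gives a perfect matching of $B\setminus\{u\}$. By Lemma B.1, the principal submatrix on $B\setminus\{u\}$ is nonsingular. The kernel vector therefore cannot vanish at $u$. Extend it by zero outside $B$. If $B$ is isolated at level $k$, the vertices of $E_k\setminus B$ have no neighbor in $B$, which gives the last statement.

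**Part (ii).** It suffices to show that the square submatrix with rows $E_k\setminus\{v\}$ and columns $C_k\setminus Q$ is nonsingular.

For each locked $w$, take an even path $w=p_0,p_1,\dots,p_{2r}=h_w$ inside $B_k(w)$. If $w\ne v$, prepend $p_{-1}=w'$, which lies outside $E_k$. These paths are disjoint. Set $x_e=1$ on the paths and on $M$, and set $x_e=0$ elsewhere. The submatrix then splits into blocks of three kinds.

- A path with $w\ne v$ has rows $p_0,\dots,p_{2r}$ and columns $p_{-1},\dots,p_{2r-1}$.
- The path from $v$ has rows $p_1,\dots,p_{2r}$ and columns $p_0,\dots,p_{2r-1}$.
- On any remaining edge of $M$, one end is a row exactly when the other is a column.

In the first two cases, pairing row $p_i$ with column $p_{i-1}$ makes the block triangular with diagonal entries $\pm1$. Blocks of the third kind are signed permutation matrices. The determinant is nonzero under this substitution, so it is a nonzero element of $\mathbb F$. ∎

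### A.3 Proofs for Section 4: Algebraic Representation

**Proof of Lemma 4.1.** When a subspace grows, null vertices remain null, and the class of a vertex that remains non-null can only grow. This proves (i). A class can double at most $q$ times and a vertex can become null only once, which proves (ii).

For (iii), suppose first that one of $u,z$ is null for $W'$. Then both are. As neither is charged, both are null for $W$, and the claim follows.

Otherwise, $u$ and $z$ lie in one $W'$-class. Each has a $W$-class that occupies more than half of this class, so the two $W$-classes coincide. Thus $W$ contains a nonzero combination of $e_u$ and $e_z$. It must be proportional to $\alpha e_u+\gamma e_z$, since otherwise $e_u$ would lie in $W'$. ∎

**Proof of Theorem 4.1.** If $T_v\in W$, take $W'=W$. Assume from now on that $T_v\notin W$. Run the search of Section A.2 and set $K=2\Delta(q+1)$.

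**Step 1: An increasing family of subspaces.** Let $k\le K$. By Lemma A.1(i), a vertex of $E_k$ outside $R\cup\{v\}$ would give an improving path of length at most $K$. An uncovered neighbor of $E_k$ other than $v$ would give one of length at most $K+1$. Neither exists. Together with Lemma A.2(ii), this yields
$$
E_k\setminus\{v\}\subseteq R\quad\text{and}\quad T_u\in\mathbb F^{C_k}\ \text{ for all }u\in E_k. \tag{A.1}
$$

Let $\mathcal I_k$ be the family of blossoms of size at most $\Delta$ that are isolated at some level in $[k,K]$. Define
$$
U_k=\{g\in\mathbb F^{C_k}:\langle g,\kappa^B\rangle=0\text{ for all }B\in\mathcal I_k\},
$$
$$
W_k=W+U_k,\qquad r_k=\dim W_k-\dim W,\qquad D_k=D(W,W_k).
$$
As $k$ grows, $C_k$ increases and $\mathcal I_k$ decreases. Hence $U_k$, $W_k$ and $D_k$ increase.

By (A.1) and Lemma A.3(i), we have $T_u\in U_k$ for all $u\in E_k$. In particular, $T_v\in W_k$ and $r_k\ge1$.

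**Step 2: Relations inside small blossoms.** Suppose that $k+\Delta\le K$, and let $B$ be an inclusion-maximal member of $\mathcal I_k$ that meets $C_k$. We claim that
$$
\kappa^B_ze_u-\kappa^B_ue_z\in U_{k+\Delta}\quad\text{for all }u,z\in B. \tag{A.2}
$$

Let $\beta$ be the base of $B$, and take $p\in B\cap C_k$. One of $\lambda(p)$ and $\lambda(p')$ is at most $k+1$. Both are at least $\lambda(\beta)$, by Lemma A.1(i) and (iii). Thus $\lambda(\beta)\le k+1$, and Lemma A.1(i) gives $B\subseteq E_{k+\Delta}\subseteq C_{k+\Delta}$.

The vector in (A.2) is orthogonal to $\kappa^B$. It remains to show that no other member of $\mathcal I_{k+\Delta}$ meets $B$. By maximality, such a member would be a proper subset of $B$. It would have the form $B_m(w)$ with $m\ge k+\Delta$, so it would be current at the end of round
$$
m+\lambda(w)+1\ge k+\Delta+\lambda(\beta)+1\ge2\lambda(\beta)+|B|.
$$
By Lemma A.1(iii), $B$ has been formed by then. This is a contradiction, and (A.2) follows.

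**Step 3: The dimension at one level.** Suppose that $k+\Delta\le m\le K$, and write $D=D_m$. Let $N_k(D)$ be the number of blossoms $B_k(w)$ that are contained in $D$ and are either active at level $k$ or of size greater than $\Delta$. We claim that
$$
r_k\le|F_k\cap D|+N_k(D). \tag{A.3}
$$

Apply Lemma A.3(ii), choosing $h_w\notin D$ whenever $B_k(w)\not\subseteq D$. The rows indexed by $E_k\setminus\{v\}$ belong to both $W$ and $U_k$. Therefore
$$
W_k=W+Y,\qquad\text{where }Y=U_k\cap\mathbb F^Q.
$$

Suppose that $B_k(w)$ is isolated at level $k$ and has size at most $\Delta$. It then belongs to $\mathcal I_k$ and meets $Q$ only in $h_w$. Every vector of $Y$ must vanish at this $h_w$. Consequently, the subspace
$$
Y_0=\{g\in Y:g_u=0\text{ for all }u\in D\}
$$
has codimension at most $|F_k\cap D|+N_k(D)$ in $Y$. To prove (A.3), it suffices to show that $Y_0\subseteq W$.

Let $g\in Y_0$. Its support lies in $C_k\setminus D\subseteq S\setminus D$. The maximal members of $\mathcal I_k$ are disjoint. Split $g$ into its restrictions to these blossoms and a remainder.

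If $u$ is in the support of the remainder, then $u$ lies in no member of $\mathcal I_k$. Hence $e_u\in U_k\subseteq W_m$. Since $u\notin D$, we have $e_u\in W$. The remainder thus lies in $W$.

Now let $g_B$ be a nonzero restriction of $g$ to a maximal member $B$. It is orthogonal to $\kappa^B$, and $\kappa^B$ has no zero entry on $B$. So $g_B$ is a linear combination of vectors
$$
\kappa^B_ze_u-\kappa^B_ue_z\qquad\text{with distinct }u,z\in B\setminus D.
$$
These vectors lie in $W_m$ by (A.2), and hence in $W$ by Lemma 4.1(iii). This shows that $g\in W$ and proves (A.3).

**Step 4: Averaging over levels.** Let $0\le i\le K-2\Delta$ and put $D=D_{i+2\Delta}$. Sum (A.3) over $k=i,\dots,i+\Delta-1$. There are three contributions.

- The sets $F_k$ are disjoint, so they contribute at most $|D|$.
- At each level, at most $|D|/\Delta$ disjoint blossoms of size greater than $\Delta$ fit in $D$. They contribute at most $|D|$ in total.
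- Count each remaining active blossom $B\subseteq D$ by giving weight $1/|B|$ to each of its vertices. By Lemma A.2(iii), these blossoms contribute at most $3|D|\log\Delta$.

We obtain
$$
\sum_{k=i}^{i+\Delta-1}r_k\le(2+3\log\Delta)\,|D_{i+2\Delta}|. \tag{A.4}
$$

**Step 5: Choice of the level.** Since $r_0\ge1$, inequality (A.4) with $i=0$ shows that $D_{2\Delta}$ is nonempty. If $|D_{i+2\Delta}|>2|D_i|$ held for all $i\in\{2\Delta,4\Delta,\dots,2q\Delta\}$, we would have $|D_K|>2^q\ge|S|$. So some $i$ in this set satisfies $|D_{i+2\Delta}|\le2|D_i|$.

By (A.4), there is a level $k\in[i,i+\Delta-1]$ with
$$
r_k\le\frac{4+6\log\Delta}{\Delta}\,|D_i|\le\frac{4+6\log\Delta}{\Delta}\,|D_k|.
$$
The subspace $W'=W_k$ has the required properties. ∎

### A.4 Proofs for Section 5: Bounds on the Number of Replacements

**Proof of Theorem 5.1.** Let $S$ consist of all vertices that are requested or covered at some time during the run. Each request adds at most two vertices to this set: the requested vertex and the far end of its path. Thus $|S|\le2n\le2^q$.

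Call request $t$ *long* if $\ell_t>2\Delta(q+1)+1$. Starting from $W=\{0\}$, update a subspace $W$ as follows.

- At a rejected request, leave $W$ unchanged.
- At an accepted request that is not long, replace $W$ by $W+\mathbb FT_{v_t}$.
- At a long request, replace $W$ by the extension $W'$ of Theorem 4.1, applied to the matching and the accepted set just before the request.

The theorem applies in the last case because the rule used a shortest improving path, and because $W$ always contains the rows indexed by the accepted set $R$.

These rows are linearly independent. Indeed, the current matching covers $R$, and the principal submatrix of $T$ on its covered vertices is nonsingular by Lemma B.1. The quantity
$$
\dim W-|R|
$$
is therefore nonnegative at all times. It starts at zero and does not increase at a request that is not long. At a long request, it changes by $\dim W'-\dim W-1$. It follows that
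$$
\#\{\text{long requests}\}\le\sum_{\text{long}}(\dim W'-\dim W)\le\frac{4+6\log\Delta}{\Delta}\sum_{\text{long}}|D(W,W')|.
$$
By Lemma 4.1(ii), the last sum is at most $(q+1)|S|\le2n(q+1)$. ∎

**Proof of Theorem 5.2.** Every path used by the rule lies in $S$, so $\ell_t\le n$. Consequently,
$$
\ell_t\le2q+3+2(q+1)\sum_{\Delta=1}^n\mathbf 1\{\ell_t>2\Delta(q+1)+1\}.
$$
Summing over $t$ and applying Theorem 5.1 gives
$$
\sum_{t=1}^n\ell_t\le n(2q+3)+4n(q+1)^2\sum_{\Delta=1}^n\frac{4+6\log\Delta}{\Delta}=O(n\log^4n).
$$
The number of replacements is at most twice this sum. ∎

## B Auxiliary Results from the Literature

**Lemma B.1 (Tutte, 1947).** *For $X\subseteq V$, the matrix $T[X,X]$ is nonsingular over $\mathbb F$ if and only if $G[X]$ has a perfect matching.*

**Lemma B.2 (Edmonds and Fulkerson, 1965).** *The subsets of $V$ that are covered by some matching of $G$ are the independent sets of a matroid. In particular, all maximal coverable subsets of a given set have the same size.*

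## Bibliography

Angelopoulos, S., C. Dürr, and S. Jin (2020). Online maximum matching with recourse. *Journal of Combinatorial Optimization* 40.

Baligacs, J., B. Bosek, P. Putra, M. Sokołowski, and A. Zych-Pawlewicz (2026). A tight lower bound for malicious online bipartite matching with limited recourse budget. arXiv:2608.22524.

Bernstein, A., J. Holm, and E. Rotenberg (2019). Online bipartite matching with amortized $O(\log^2n)$ replacements. *Journal of the ACM* 66. arXiv:1707.06063.

Bosek, B., D. Leniowski, P. Sankowski, and A. Zych (2014). Online bipartite matching in offline time. *Proceedings of FOCS*.

Buchbinder, N., A. Gupta, D. Hathcock, A. R. Karlin, and S. Sarkar (2024). Maintaining matroid intersections online. *Proceedings of SODA*.

Chaudhuri, K., C. Daskalakis, R. D. Kleinberg, and H. Lin (2009). Online bipartite perfect matching with augmentations. *Proceedings of INFOCOM*.

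Csóka, E. and G. Lippner (2017). Invariant random perfect matchings in Cayley graphs. *Groups, Geometry, and Dynamics* 11.

Cunningham, W. H. and J. F. Geelen (1997). The optimal path-matching problem. *Combinatorica* 17.

Edmonds, J. (1965). Paths, trees, and flowers. *Canadian Journal of Mathematics* 17.

Edmonds, J. and D. R. Fulkerson (1965). Transversals and matroid partition. *Journal of Research of the National Bureau of Standards* 69B.

Gabow, H. N. (2017). The weighted matching approach to maximum cardinality matching. *Fundamenta Informaticae* 154.

Grove, E. F., M.-Y. Kao, P. Krishnan, and J. S. Vitter (1995). Online perfect matching and mobile computing. *Proceedings of WADS*.

Hopcroft, J. E. and R. M. Karp (1973). An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. *SIAM Journal on Computing* 2.

Huang, Z., N. Kang, Z. G. Tang, X. Wu, Y. Zhang, and X. Zhu (2020). Fully online matching. *Journal of the ACM* 67.

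Karp, R. M., U. V. Vazirani, and V. V. Vazirani (1990). An optimal algorithm for on-line bipartite matching. *Proceedings of STOC*.

Leighton, T. and S. Rao (1999). Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *Journal of the ACM* 46.

Llancamán, M. and J. A. Soto (2026). Deterministic online matching under short augmenting paths and restricted vertex reassignments. arXiv:2609.19001.

Micali, S. and V. V. Vazirani (1980). An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs. *Proceedings of FOCS*.

Tutte, W. T. (1947). The factorization of linear graphs. *Journal of the London Mathematical Society* 22.
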